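\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\def\Z{{\mathbb Z}}\def\N{{\mathbb N}}\def\E{{\mathbb E}}
\def\1{{\bf 1}}\def\eps{\varepsilon}\def\ii{{\rm i}}
\def\cS{{\mathcal S}}\def\cW{{\mathcal W}}\def\cG{{\mathcal G}}
\def\cE{{\mathcal E}}\def\cD{{\mathcal D}}\def\cC{{\mathcal C}}
\def\cT{{\mathcal T}}\def\cO{{\mathcal O}}
\def\sP{{\sf P}}\def\sQ{{\sf Q}}\def\sB{{\sf B}}
\def\tr{{\rm tr}\,}\def\gap{{\rm gap}}

\begin{document}
\title{The spectral gap of the cold stochastic Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the Glauber dynamics of the Ising model in a cube of side $L$ with plus boundary conditions, at inverse temperature at least a constant times $\log L$. We show that its spectral gap is of order one in every dimension $d\ge3$. This answers a question of Caputo, Martinelli, Simenhaus and Toninelli, whose lower bound in $d=3$ was of order $1/L$. The main step is to prove that the Laplacian of the graph of plane partitions has its spectrum bounded away from zero. For this we compare the partition, near each of its supporting planes, with a free surface held under a wall.
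\end{abstract}

\section{Introduction and results}

Fisher and Huse (1987) traced the slowest relaxation of a pure Ising phase to rare droplets of the opposite phase. A droplet of diameter $r$ has probability about $\exp(-cr^{d-1})$ and, according to Lifshitz (1962), it lives for a time of order $r^2$. This suggests that relaxation is exponential in time precisely when $d\ge3$, with $d=3$ as the borderline case.

Place spins $\sigma_x=\pm1$ on $\{1,\dots,L\}^d$ and set $\sigma_x=+1$ outside. The energy is $-\sum_{x\sim y}\sigma_x\sigma_y$. Under the \emph{Glauber dynamics} at inverse temperature $\beta$, a flip that changes the energy by $\Delta$ occurs at rate $(1+e^{\beta\Delta})^{-1}$. Let $\gap(L,\beta)$ be the smallest nonzero eigenvalue of minus the generator. Our main result is the following.

\begin{theo}\label{main}
There is a constant $\gamma>0$ such that for all $d\ge3$, $L\ge1$ and $0\le\beta<\infty$,
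\[
\gamma-2L^de^{-2\beta}\le\gap(L,\beta)\le1 .
\]
In particular the gap is of order one, uniformly in $L$ and in $\beta\ge\frac d2\log L+C$, for an absolute constant $C$.
\end{theo}

The constant $\gamma$ comes from a combinatorial inequality. Let $\N=\{1,2,\dots\}$. A \emph{plane partition} is a finite lower set $\Pi\subset\N^3$ for the coordinatewise order. The \emph{corner process} $(\Pi_t)$ starts from $\emptyset$ and adds or removes each site at rate $1/2$, provided the result is a plane partition. Its Dirichlet form is
\[
\cE(\psi)=\frac12\sum_{\{\Pi,\Pi'\}}(\psi(\Pi)-\psi(\Pi'))^2,
\]
the sum being over unordered pairs that differ by one site.

\begin{theo}\label{pp}
There is $\gamma>0$ such that $\cE(\psi)\ge\gamma\sum_\Pi\psi(\Pi)^2$ for every finitely supported function $\psi$ on plane partitions.
\end{theo}

Thus the corner process is empty at time $t$ with probability at most $e^{-\gamma t}$. Theorem \ref{pp} is proven in Sections \ref{free} to \ref{sum}. The link with the Ising model is the next lemma. Let $\tau_+$ be the time at which the dynamics with $\beta=\infty$ reaches the all plus configuration.

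\begin{lm}\label{tau}
For $d\ge3$, every $L$, every initial configuration and every $\gamma'<\gamma$, we have $\E e^{\gamma'\tau_+}<\infty$.
\end{lm}

Bodineau and Martinelli (2002) proved that in $d=2$ the gap is at most $1/L$, up to logarithms, at all subcritical temperatures. Caputo, Martinelli, Simenhaus and Toninelli (2011) treated the regime $\beta\ge C\log L$. They showed that the gap is of order $1/L$ in $d=2$ and at least $c/L$ in $d=3$. They asked for its order in $d=3$, suggesting either a negative power of $\log L$ or a constant. To our knowledge, nothing better than a negative power of $L$ was known in any dimension $d\ge3$.

More is known about typical times. The time $\tau_+$ was bounded by Fontes, Schonmann and Sidoravicius (2002), by Caputo et al.\ (2011) and by Lacoin (2013). Mixing times $L^{2+o(1)}$ for stepped surfaces were obtained by Caputo, Martinelli and Toninelli (2012) and by Aggarwal and Toninelli (2026). Estimates of this kind bound the gap only by the inverse of the typical time. For fixed temperature in $d=2$, see Ganguly and Gheissari (2026).

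We use the comparison by which Ferrari, Fontes, Niederhauser and Vachkovskaia (2004), following Dunlop, Ferrari and Fontes (2002), control a harness next to a wall. A free surface that is displaced by more than its moderate deviations does not meet the constraint. By attractiveness it is then a barrier for the constrained surface. Our free surface is a random stepped surface on a cylinder, and we apply the comparison in strips of many widths (Lemma \ref{max}). The outcome is that a surface lagging a distance $H$ behind a plane, in a square of side $\ell$, pays $cH^2/\ell^2$ in Dirichlet form, with no logarithmic loss (Propositions \ref{static} and \ref{local}). On a suitable scale, $H^2/\ell^2$ also bounds the area of the set of normals of the planes that support the surface in that square. Every plane partition has supporting planes with all positive normals, so the payments add up to a constant.

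Several other ideas are borrowed. The block decomposition in Section \ref{ising} and the use of nearly flat stepped surfaces as local barriers come from Caputo et al.\ (2011). The auxiliary dynamics of Lemma \ref{cov} and its linear drift go back to Luby, Randall and Sinclair (2001) and Wilson (2004). Counting normals is the Aleksandrov--Bakelman--Pucci method, in a form close to that of Caffarelli and Silvestre (2009).

We end with a remark on the range of $\beta$. The prediction of Fisher and Huse concerns fixed $\beta$. Our proof discards thermal excitations, and we do not obtain that case.

\section{From plane partitions to the Ising model}\label{ising}

In this section we assume Theorem \ref{pp}.

\begin{proof}[Proof of Lemma \ref{tau}]
Let $d=3$. At $\beta=\infty$, with plus spins outside $\N^3$ and minus spins inside, the plus sites of $\N^3$ evolve as the corner process. By attractiveness, $\tau_+$ is at most the exit time of $\Pi_t$ from $\cO=\{\Pi:(L,L,L)\notin\Pi\}$.

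An element of $\cO$ is determined by its $3L$ sections $\{x_a=l\}$, $l\le L$, which are Young diagrams, and all its possible moves take place in these sections. So, for some $C_L$, the set $\cO$ has at most $e^{C_L\sqrt v}$ elements of volume $v$, and each has at most $C_L\sqrt{v+1}$ neighbors. Put $\phi=C_L\sqrt{|\Pi|+v_0}$, so that $e^{-\phi}\in\ell^2(\cO)$. We conjugate the generator $\mathcal L$ by $e^\phi$, as in Davies (1989). For $\psi$ with finite support in $\cO$,
\begin{align*}
\langle e^{-\phi}\psi,\mathcal L e^{\phi}\psi\rangle
&=-\cE(\psi)+\sum_{\{\Pi,\Pi'\}}\big(\cosh(\phi(\Pi)-\phi(\Pi'))-1\big)\psi(\Pi)\psi(\Pi')\\
&\le(-\gamma+C'_Lv_0^{-1/2})\|\psi\|^2 .
\end{align*}
Apply this to the process killed outside a finite subset of $\cO$, use Cauchy--Schwarz, and let the subset increase to $\cO$. The probability of staying in $\cO$ up to time $t$ is at most
$\|e^{-\phi}\|\,e^{\phi(\emptyset)}\exp\{(-\gamma+C_L'v_0^{-1/2})t\}$. Now take $v_0$ large.

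Let $d\ge4$. A layer with plus spins below it and minus spins above it follows the dynamics of dimension $d-1$, and once it is all plus it stays so. By attractiveness, $\tau_+$ is stochastically smaller than a sum of $L$ independent copies of its analogue in dimension $d-1$. Induction ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A single spin, used as a test function, gives the upper bound. Minus the generator is similar to a symmetric matrix $S_\beta$. Its diagonal entries are the total jump rates, and its entry for a flip is $-1/(2\cosh(\beta\Delta/2))$. As $\Delta\in4\Z$, the limit $S_\infty$ satisfies $\|S_\beta-S_\infty\|\le2L^de^{-2\beta}$.

The matrix $S_\infty$ has one block for each class of configurations connected by flips with $\Delta=0$. This block is minus the generator of the $\beta=\infty$ dynamics killed on leaving the class. The all plus configuration gives the eigenvalue $0$. Every other class is left by time $\tau_+$, so by Lemma \ref{tau} its eigenvalues are at least $\gamma$. Weyl's inequality gives the lower bound.
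\end{proof}

\section{The free surface}\label{free}

Give the site $x\in\Z^3$ the position $(i,j)=(-x_3,x_1-x_2)$ and the height $x_1-x_3$. A lower set of $\Z^3$ then consists of the sites lying weakly below a \emph{surface}, that is, a function $X$ with
\[
X(i+1,j)\ge X(i,j)+1,\qquad X(i,j+1)-X(i,j)\in\{0,1\}.
\]
To a plane partition we associate the surface of $\Pi\cup(\Z^3\setminus\N^3)$, allowing the value $+\infty$. A \emph{flip} changes one value of $X$ by one. Dynamics are built from two Poisson clocks of rate $1/2$ at each position, for upward and downward flips. This construction preserves the pointwise order.

Let $\cS$ be a small closed disc centered at $(\frac13,\frac13,\frac13)$ in the plane $\nu_1+\nu_2+\nu_3=1$. A plane with normal $\nu\in\cS$ is the graph of
\[
P(i,j)=i/\varrho+pj+{\rm const},\qquad \varrho=\nu_1+\nu_2,\quad p=\nu_2/\varrho .
\]
Thus $\varrho$ is close to $2/3$ and $p$ is close to $1/2$. Until the end of Section \ref{wall} we fix such a $P$, with $0.6\le\varrho\le0.7$, a large integer $\ell$, and a number $H$ with
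\begin{equation}\label{range}
\ell^{1/10000}\le H\le\ell^{1/100}.
\end{equation}
Put $N=4\ell+1$ and $\zeta=(\log\ell)^2$, and assume that $W=N/\varrho$ is an integer. The constants $c,C$ do not depend on $P,\ell,H$. A quantity is \emph{negligible} if it is uniformly $O(\ell^{-k})$ for every $k$.

We consider surfaces on $|j|\le3\ell$ with $X(i+N,j)=X(i,j)+W$. We call $X(\cdot,j)$ the \emph{line} $j$. Modulo $W$ it is a set $\xi_j\subset\Z_W$ of $N$ particles. The \emph{lag} is $w=P-X$. Let $\bar w_j$ be its mean and $M_j$ its maximum on line $j$. If $I$ is the arc $(X(i,j),X(i',j)]$, with $0\le i'-i\le N$, then
\begin{equation}\label{count}
\varrho\,(w(i',j)-w(i,j))=|\xi_j\cap I|-\varrho|I| .
\end{equation}

Let $T_s(\xi,\xi')=e^{sD}$ if $\xi'$ arises from $\xi$ by moving $D$ particles one step forward, and $T_s(\xi,\xi')=0$ otherwise. Since $N$ is odd, $T_s$ is the $N$-th exterior power of $1+e^sS$, where $S$ is the shift on $\Z_W$. It is therefore a normal matrix. Its eigenvalues are the products of $1+e^{s+\ii\omega}$ over $N$ distinct modes $\omega\in\frac{2\pi}W\Z\cap(-\pi,\pi]$. The largest modulus is attained by the set $\mathcal F$ of the $N$ modes nearest to $0$. The corresponding unit eigenvector $\Omega$ is a Vandermonde determinant. It can be taken positive, and it does not depend on $s$. Write the eigenvalue as $e^{N\varphi(s)}$. Then
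\[
\varphi'(0)=\frac12,\qquad
\varphi''(s)=\frac1{2N}\sum_{\omega\in\mathcal F}\frac{1+\cosh s\cos\omega}{(\cosh s+\cos\omega)^2}.
\]
Hence $\varphi''\le C$ everywhere and $\varphi''\ge c$ on $[-1,1]$. If $\cS$ is small, we can fix $s\in[-\frac12,\frac12]$ with $\varphi'(s)=p$.

Put $\hat T=e^{-N\varphi(s)}T_s$. Run the Markov chain with transitions $\hat T(\xi,\xi')\Omega(\xi')/\Omega(\xi)$ from its invariant law $\Omega^2$, and label the particles so that $\bar w_{-3\ell}\in[0,1/\varrho)$. This defines the law $\pi$ of the \emph{free surface}. It has the following properties.
\begin{itemize}
\item[(F1)] Given the lines outside an interval $(a,b)$, the surface is uniform among all fillings.
\item[(F2)] Each $\xi_j$ is determinantal, with kernel the projection on the modes in $\mathcal F$.
\item[(F3)] The numbers $D_j$ of particles that move between consecutive lines are independent, with $\log\pi(e^{tD_j})=N(\varphi(s+t)-\varphi(s))$. The sequence $(D_j)$ is independent of any single $\xi_{j_0}$.
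\end{itemize}
Property (F3) holds because $\Omega$ is a left and right eigenvector of every $T_s$. For the same reason (F2) and (F3) remain true if $s$ varies with $j$.

The fillings that stay below a given wall form a distributive lattice. So their uniform measure satisfies the FKG inequality, and it increases stochastically with the boundary lines and with the wall. For a determinantal process with projection kernel $\sP$, the number of points in a set with indicator $\sQ$ is a sum of independent Bernoulli variables, with variance $\frac12\|[\sP,\sQ]\|_2^2$ (Hough, Krishnapur, Peres and Vir\'ag (2006)). Here $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms.

\begin{lm}\label{comm}
If $\sP$ projects on a set of consecutive modes and $\sQ$ is the indicator of an arc, then $\|[\sP,\sQ]\|_1\le C\log\ell$.
\end{lm}

\begin{proof}
Identify $\Z_W$ with the roots of unity. Summing a geometric series, we see that each nonzero block of the commutator is a difference of two matrices which, up to diagonal unitary factors, equal $W^{-1}(z-z')^{-1}$. Here $z$ is in the arc and $z'$ is outside it. Let $\alpha,\alpha'$ be the points of the circle midway between two consecutive roots at the ends of the arc, and let $m(z)=|z-\alpha|/|z-\alpha'|$. The map $(z-\alpha)/(z-\alpha')$ sends the arc and its complement to opposite half-lines. Hence, up to a constant phase,
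\[
\frac1{z-z'}=|\alpha-\alpha'|\int_0^\infty\frac{e^{-tm(z)}}{z-\alpha'}\,\frac{e^{-tm(z')}}{z'-\alpha'}\,dt .
\]
The integrand has rank one. So the trace norm of this matrix is at most
$\sum_z|\alpha-\alpha'|/(|z-\alpha||z-\alpha'|)\le CW\log W$.
\end{proof}

\begin{lm}\label{expm}
Let $1\le q\le W$ be an integer and let $j_1<\dots<j_n$ have gaps at least $q$. For arcs $I_l$ and signs $\theta_l=\pm1$,
\[
\pi\Big(\exp\sum_l\theta_l(|\xi_{j_l}\cap I_l|-\varrho|I_l|)\Big)\le\prod_l\exp(C|I_l|/q+C\log\ell).
\]
\end{lm}

\begin{proof}
Let $y(\omega)=q\log|1+e^{s+\ii\omega}|$, minus its value at the largest mode of $\mathcal F$. Let $\sP_1,\sP_{-1},\sP_0$ project on the modes with $y\ge1$, with $y\le-1$, and on the others. The function $y$ decreases with $|\omega|$, with slope at most $-cq$ near the edge of $\mathcal F$. So $\tr\sP_0\le CW/q$.

Put $G=e\sP_1+\sP_0+e^{-1}\sP_{-1}$, and let $\sB^2$ be $e^{-\tr\sP_1}$ times the $N$-th exterior power of $G$. Comparing eigenvalues gives $\sB\Omega=\Omega$ and $|\hat T|^q\le\sB^2$. Thus $\hat T^g=\sB U_g\sB$ with $\|U_g\|\le1$ for $g\ge q$. It follows that
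\[
\pi\Big(\prod_l e^{\theta_l|\xi_{j_l}\cap I_l|}\Big)\le\prod_l\big\|\sB e^{\theta_l|\xi\cap I_l|}\sB\big\| .
\]
Drop the index $l$ and let $\sQ$ be the indicator of $I$. With $\log_+x=\log\max(x,1)$,
\[
\log\big\|\sB e^{\theta|\xi\cap I|}\sB\big\|\le\tr\log_+\big(G^{1/2}(1+(e^\theta-1)\sQ)G^{1/2}\big)-\tr\sP_1 .
\]
By Lidskii's inequality $\tr\log_+$ is Lipschitz for the trace norm. By Lemma \ref{comm} we may therefore replace $\sQ$ by $\sum_\iota\sP_\iota\sQ\sP_\iota$, at a cost $C\log\ell$. The block $\iota=-1$ then contributes nothing, and the block $\iota=0$ at most $C\,\tr\sP_0\sQ\le C|I|/q$. An eigenvalue $x$ of $\sP_1\sQ\sP_1$ contributes
$1+\log(1+(e^\theta-1)x)\le1+\theta x+Cx(1-x)$.
Finally, $\sum x=\varrho|I|+O(|I|/q)$ and $\sum x(1-x)=\|\sP_1\sQ(1-\sP_1)\|_2^2\le C\log\ell$.
\end{proof}

\section{Moderate deviations for the free surface}

Call line $j$ \emph{$(\rho,u)$-rough} if $|w(i,j)-w(i',j)|>u$ for some $|i-i'|\le\rho$. For $v=(i,j)$ with $j>-3\ell$, let $n_v$ be the length of the maximal run of consecutive particles of $\xi_{j-1}$ that contains $X(i,j-1)$.

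\begin{lm}\label{up}
{\rm(a)} $\pi(|\bar w_j|\ge u)\le Ce^{-cu^2}$ and $\pi(\max|w|\ge u)\le\ell^Ce^{-cu}$.

{\rm(b)} Let $\zeta\le u\le H$ and $\sqrt\ell\le\rho\le N$. The probability that at least $r/4$ of $r$ given lines are $(\rho,u)$-rough is at most $\exp(-cru^2/\rho)$.

{\rm(c)} With probability at least $1-e^{-cH^3}$, for all $v$, all $j$ and all intervals $I$ with $|I|\ge\sqrt\ell$,
\begin{equation}\label{runs}
n_v\le H^3,\qquad\sum_{i\in I}n_{(i,j)}^4\le C|I| .
\end{equation}
\end{lm}

\begin{proof}
(a) The first bound follows from (F3) and $\varphi''\le C$. For the second, add \eqref{count} and Lemma \ref{expm} with $n=1$, $q=W$.

(b) A rough line has an arc $I$ with $|I|\le3\rho$ and $\big||\xi_j\cap I|-\varrho|I|\big|\ge u/2$. Indeed, take the arc in \eqref{count}, or its first $3\rho$ sites if it is longer. Let $q=\lceil C_1\rho/u\rceil$. On the event in question, $n=\lceil r/4q\rceil$ rough lines are congruent modulo $q$. There are at most $\ell^{Cn}$ choices of lines, arcs and signs. For $C_1$ large, Lemma \ref{expm} bounds the probability by $(\ell^Ce^{-3u/8})^n\le e^{-nu/4}$.

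(c) By Hadamard's inequality, $\pi(A\subset\xi_j)\le\varrho^{|A|}$. This gives the first bound. It also shows that a polynomial in the occupation variables with positive coefficients has at most the mean that it has for independent variables of density $\varrho$. Let $R_x=\sum_{k\le H^3}k^5\1\{[x,x+k)\subset\xi_{j-1}\}$. In the independent case these variables are at most $H^{18}$, have bounded mean, and have range of dependence $H^3$. So H\"older's inequality gives
\[
\pi\Big(\exp\Big\{H^{-22}\sum_{x\in A}R_x\Big\}\Big)\le\exp(CH^{-22}|A|)
\]
for arcs with $\sqrt\ell\le|A|\le7\sqrt\ell$. As $\sqrt\ell\ge H^{50}$, we get $\sum_AR_x\le C|A|$ for all such arcs, except with probability $e^{-H^3}$. If $\max|w|\le H^3$ and all runs are at most $H^3$, the runs that meet $k\in[\sqrt\ell,2\sqrt\ell+2]$ consecutive particles lie in an arc of length $3k$. This proves \eqref{runs} for $|I|=k$. Longer intervals are disjoint unions of these.
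\end{proof}

We also need two lower bounds. Let $\cT$ be the event that $w\ge H$ on $|j|\le\ell$, that $w\ge-\zeta$ everywhere, and that $|w|\le\zeta$ on the lines $\pm2\ell$.

\begin{lm}\label{low}
{\rm(a)} $\pi(\cT)\ge e^{-C_0H^2}$ for a constant $C_0$.

{\rm(b)} For every $\eps>0$ there is $\eta>0$ such that, for $\ell$ large, every $j_0$ and every interval $I$ with $|I|\le\eta\ell$,
\[
\pi(w\ge2H\text{ on }I\times\{j_0\})\ge e^{-\eps H^2}.
\]
\end{lm}

\begin{proof}
If $\pi'(E)\ge1/2$ and $\pi'$ has entropy $\mathcal H$ relative to $\pi$, then $\pi(E)\ge e^{-2\mathcal H-2}$. We construct $\pi'$ in each case.

(a) Let $s$ vary with $j$, so that $\varphi'$ equals $p-2H/\ell$ on the steps between the lines $-2\ell$ and $0$, and $p+2H/\ell$ between $0$ and $2\ell$. By (F3), $\mathcal H\le C\ell N(H/\ell)^2\le CH^2$. Under $\pi'$, Lemma \ref{up}(a) holds for $w-2H(2-|j|/\ell)^+$. Hence $\pi'(\cT)\ge1/2$.

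(b) Fix an integer $J$ and put $\kappa=\sum_{k\le J}1/k$ and $n=\lceil H^{3/2}\rceil$. Let
\[
D(z)=\prod_{k\le J}(z^k-\epsilon_k)^n,\qquad f(z)=2n\sum_{k\le J}\log(1-\bar\epsilon_kz^k),
\]
so that $\log|D|^2={\rm Re}f$ on the unit circle. Write $z_i=e^{2\pi\ii P(i,j_0)/W}$ and fix $i_0\in I$. Choose $\epsilon_k=O(H^{-1/2})$ so that, uniformly on $|z|\le2$,
\[
f(z)=\frac{20\pi\ii H}{\kappa}\sum_{k\le J}\frac{(z/z_{i_0})^k}k+O(H^{1/2}).
\]
Let $\pi'$ have density proportional to $\prod_{z\in\xi_{j_0}}|D(z)|^2$. Let $\mathcal V$ be the space of polynomials of degree less than $N+\deg D$. Under $\pi'$ the set $\xi_{j_0}$ is determinantal, with kernel the projection $\sP'$ on the multiples of $D$ in $\mathcal V$.

The zeros $\alpha_m$ of $D$ have modulus at most $1/2$. The Takenaka functions
\[
e_m(z)=\frac{(1-|\alpha_m|^2)^{1/2}}{1-\bar\alpha_mz}\prod_{l<m}\frac{z-\alpha_l}{1-\bar\alpha_lz}
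\]
are orthonormal on the circle and orthogonal to the multiples of $D$. They are bounded by $C^{\deg D}$ on $|z|=3/2$, and $\deg D=o(N)$. So they differ by $O(e^{-cN})$ from their Taylor truncations in $\mathcal V$, which span the orthogonal complement of the range of $\sP'$ in $\mathcal V$. On the circle $|e_m|^2$ is a Poisson kernel, and therefore
\begin{equation}\label{dens}
\sP'(z,z)=\varrho+W^{-1}{\rm Re}(zf'(z))+O(e^{-cN}).
\end{equation}
By Jensen's inequality, $\mathcal H\le\sum_z{\rm Re}f(z)(\sP'(z,z)-\varrho)\le CH^2/\kappa$. This is at most $\eps H^2/3$ if $J$ is large.

The kernel $\sP'$ differs from the projection on $\mathcal V$ by a projection of rank $\deg D$. By Lemma \ref{comm}, the number of particles in an arc has variance $O(H^{3/2})$. By Bernstein's inequality, all these numbers are within $H^{0.9}$ of their means with probability tending to one. By \eqref{dens}, the mean for an arc $A$ is $\varrho|A|+O(1)$ plus the increment of ${\rm Im}f/2\pi$ along $A$. Also $|\bar w_{j_0}|\le\zeta$ with probability tending to one, by (F3). Now \eqref{count} gives first $w(\cdot,j_0)=O(H)$, and then
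\[
w(i,j_0)={\rm Im}f(z_i)/(2\pi\varrho)+o(H).
\]
This exceeds $2H$ on $I$ if $\eta=1/(2J)$.
\end{proof}

\section{Moderate deviations for the wall process}\label{wall}

Fix intervals $I_\pm$ of length at most $\eta\ell$. Let $\cW$ be the set of surfaces with $|w|\le\zeta$ on the lines $\pm2\ell$ that stay below the following \emph{wall}:
\[
X\le P+H\ \text{ on }|j|\le2\ell,\qquad X\le P-H\ \text{ on }I_\pm\times\{\pm\ell\}.
\]
Note that $\cT\subset\cW$. The \emph{wall process} performs, at rate $1/2$, each flip in $|j|<2\ell$ that stays in $\cW$. It is reversible for the restriction of $\pi$ to $\cW$, which we do not normalize. Let $\cD$ be its Dirichlet form, and $\cD_{ab}$ the part due to flips with $a<j<b$. Let $\pi_{ab}$ be the law given $\cW$ and the lines outside $(a,b)$. Put
\[
A=\Big\{\max_{|j|\le\ell/4}M_j>H/4\Big\}.
\]

\begin{prop}\label{static}
There is $\eta>0$ such that the following holds for $\ell$ large. There are a negligible $\eps_\ell$ and a set $\cG\subset\cW$ with $\pi(\cW\setminus\cG)\le e^{-(C_0+1)H^2}$ such that, for all $\psi$ vanishing outside $\cG$,
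\[
\pi(\psi^2\1_A)\le C\ell^2H^{-2}\cD(\psi)+\eps_\ell\,\pi(\psi^2).
\]
\end{prop}

We begin with the comparison with a displaced free surface.

\begin{lm}\label{max}
Let $m_{ab}=\max(M_a,M_b,0)+3\zeta$. For $-\ell\le a<b\le\ell$, the event $\{\max_{a<j<b}M_j>m_{ab}\}$ has negligible $\pi_{ab}$-probability, uniformly in the boundary lines. For all $a<b$ the same is true of the uniform filling without wall.
\end{lm}

\begin{proof}
Lower an independent free surface by $k=\lceil\max(M_a,M_b,0)+\zeta\rceil$. By Lemma \ref{up}(a), outside a negligible event it is below the given lines $a,b$, it is below $P$, and its lag is at most $k+\zeta\le m_{ab}$. Condition it on its lines $a,b$, when these lie below the given ones, and on respecting the wall. It is then a uniform filling, and so it is stochastically below $\pi_{ab}$.
\end{proof}

The two low parts of the wall have little effect far from them.

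\begin{lm}\label{far}
If $\eta$ is small, the event $\{\max_{|j|\le\ell/2}M_j>H/20\}$ has negligible $\pi_{-2\ell,2\ell}$-probability, uniformly in the boundary lines.
\end{lm}

\begin{proof}
By Lemma \ref{up}(a) and (b), with $\rho=N$ and $u=H/200$, there is $\eps>0$ with the following property. If $\pi(E)\ge e^{-3\eps H^2}$, then under $\pi(\cdot|E)$, outside a negligible event,
\begin{equation}\label{star}
\text{among any $\lfloor\ell/4\rfloor$ consecutive lines, one has }M_j\le H/100 .
\end{equation}
Take $\eta$ from Lemma \ref{low}(b), and let $E=\{w\ge2H\text{ on }I_+\times\{\ell\}\}$. Under $\pi(\cdot|E)$ we may apply Lemma \ref{max} to all pairs $(a,b)$ that do not enclose the line $\ell$. Together with \eqref{star}, this gives $M_{\pm2\ell}\le H/50$ with probability at least $1/2$. Hence there is a pair $\omega'$ of lines $\pm2\ell$, with lag at most $H/50$, such that $\pi(E|\omega')\ge\frac12e^{-\eps H^2}$.

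A pair $\omega$ with $|w|\le\zeta$ lies below $\omega'$ after being lowered by $\lfloor H\rfloor$. So, given $\omega$, we have $w\ge H$ on $I_+\times\{\ell\}$ with probability at least $\frac12e^{-\eps H^2}$. The same holds for $I_-$. The FKG inequality given $\omega$, and Lemma \ref{up}(a), now yield $\pi(\cW)\ge e^{-3\eps H^2}$.

By \eqref{star} and Lemma \ref{max}, under $\pi(\cdot|\cW)$ we have $M_j\le H/100+3\zeta$ for $|j|\le\ell/2$, outside a negligible event. Lowered by $\lceil2\zeta\rceil$, this surface is stochastically below $\pi_{-2\ell,2\ell}$, for any admissible boundary lines.
\end{proof}

Say that $F$ is \emph{Lipschitz} if a flip changes it by at most one. For a flip $\{X,X'\}$ at $v$, the number $n_v$ is the same in $X$ and $X'$.

\begin{lm}\label{cov}
Let $r=b-a$. For Lipschitz $F$ and any $g$,
\begin{align*}
|{\rm Cov}_{\pi_{ab}}(F,g)|&\le r^2\sum_{\{X,X'\}}\pi_{ab}(X)\,n_v^2\,|g(X)-g(X')|,\\
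{\rm Var}_{\pi_{ab}}(g)&\le r^2\sum_{\{X,X'\}}\pi_{ab}(X)\,n_v^2\,(g(X)-g(X'))^2 .
\end{align*}
\end{lm}

\begin{proof}
Consider the columns of $\Z^3$ in the direction $x_3$, modulo the period. Let $\mathcal L^*$ resample the height of each column with $a<j<b$, at rate one, uniformly among the allowed values. This dynamics is attractive and reversible for $\pi_{ab}$.

Ignore the wall for a moment. Given the lines $j\pm1$, the value $X(i,j)$ is the average of $X(i,j\pm1)$, rounded up or down. The indices $i$ for which there is a choice split into groups, one for each column. The particles $X(i,j-1)$ of a group are consecutive, so a group has $n\le n_v$ elements. Resampling rounds up a uniformly distributed number of them, between $0$ and $n$. Hence the line sums $Z_j=\sum_{i\bmod N}X(i,j)$ have the drift of a harness. With the wall,
\[
\mathcal L^*Z_j=\tfrac12(Z_{j-1}+Z_{j+1})-Z_j-Y_j .
\]
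Here $Y_j$ is half the sum, over the columns, of the amount by which the highest value allowed by the neighbors exceeds the wall. It is increasing in $X$.

Couple monotonically two copies that start one flip apart. The expected differences of their line sums form a nonnegative subsolution of the heat equation, vanishing at $a$ and $b$. So their sum has time integral at most $r^2$. Two ordered fillings are joined by a monotone sequence of flips. Therefore a flip changes $U=(-\mathcal L^*)^{-1}(F-\pi_{ab}(F))$ by at most $r^2$. Taking for $F$ an eigenfunction shows that $\mathcal L^*$ has gap at least $r^{-2}$.

Now ${\rm Cov}(F,g)$ is the sum over columns of the expected conditional covariance of $U$ and $g$. Likewise ${\rm Var}(g)$ is at most $r^2$ times the sum of the expected conditional variances. In a column with $n+1$ equally likely values, a covariance is at most a quarter of the product of the two oscillations. The oscillation of $U$ is at most $nr^2$, and that of $g$ is at most the sum of its $n$ absolute increments. Both bounds follow.
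\end{proof}

\begin{lm}\label{two}
Let $\psi\ge0$ vanish unless $X\in\cW$ and \eqref{runs} holds, and let $\mu=\psi^2\pi$ be a probability. Let $J\subset(a,b)$ and $r=b-a$. Let $m\ge0$ depend only on the lines outside $(a,b)$, with $\pi_{ab}(\max_JM_j>m)$ uniformly negligible. Then, up to negligible terms,
\begin{equation}\label{crude}
\mu\big(\max\nolimits_JM_j>m\big)\le Cr^2H^6\cD_{ab}(\psi).
\end{equation}
Moreover, let $\sqrt\ell\le\rho\le N$ and $V^2\ge\zeta^2r^3\rho$. Up to negligible terms,
\begin{equation}\label{fine}
\mu(F\ge V)\le Cr^5\ell V^{-2}\cD_{ab}(\psi),\qquad
F=\sum_{j\in J}\max_{|I|=\rho}\sum_{i\in I}(w(i,j)-m)^+ ,
\end{equation}
where the maximum is over intervals.
\end{lm}

\begin{proof}
For any event $E$ we have $\pi_{ab}(\psi^2\1_E)\le2{\rm Var}_{\pi_{ab}}(\psi)+2\pi_{ab}(E)\pi_{ab}(\psi^2)$. A flip that changes $\psi$ has $n_v\le H^3$. So Lemma \ref{cov} gives \eqref{crude}.

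The function $F$ is Lipschitz and polynomially bounded, so $\pi_{ab}(F)\le1$. Put $\theta=\zeta/V$, $\phi=\psi\min(1,e^{\theta(F-V)})$ and $g=\phi^2$. Orient each flip so that $\phi(X)\ge\phi(X')$. Then
\[
g(X)-g(X')\le2\theta g(X)(F(X)-F(X'))^++2\phi(X)|\psi(X)-\psi(X')| .
\]
The right side vanishes unless $X$ satisfies \eqref{runs}. Fix a maximizing interval of $X$ in each line. Then $F(X)>F(X')$ only for flips inside these intervals. Lemma \ref{cov}, \eqref{runs} and Cauchy--Schwarz give
\[
\pi(Fg)\le\pi(g)+C\theta r^3\rho\,\pi(g)+Cr^2\big(r\ell\,\pi(g)\,\cD_{ab}(\psi)\big)^{1/2}.
\]
On $\{F<V/2\}$ we have $g\le e^{-\zeta}\psi^2$, so $\pi(Fg)\ge\frac V2(\pi(g)-e^{-\zeta})$. By the hypothesis on $V$, the first two terms on the right are at most $\frac V4\pi(g)$. Hence $\pi(g)\le4e^{-\zeta}+Cr^5\ell V^{-2}\cD_{ab}(\psi)$. Since $\mu(F\ge V)\le\pi(g)$, we get \eqref{fine}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{static}]
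Let $r_0\in(\ell/200,\ell/100]$ be a power of two and $r_k=2^{-k}r_0$. Let $k_*$ be the first $k$ with $r_k\le\ell/H^4$. For $0\le k\le k_*$ put
\[
u_k=\frac H{40(k+1)^2},\qquad\rho_k=\Big\lfloor\frac{\eta_1r_k}{(k+1)^4}\Big\rfloor,\qquad V_k=\frac{r_k\rho_ku_k}4 .
\]
A \emph{$k$-block} is a dyadic interval of $r_k$ lines contained in $|j|\le\ell/4+10r_k$. Let $\cG$ be the part of $\cW$ where \eqref{runs} holds and, for all $k$, every $k$-block has fewer than $r_k/4$ lines that are $(\rho_k,u_k)$-rough. Since $r_ku_k^2/\rho_k\ge H^2/(1600\eta_1)$, Lemma \ref{up} gives the bound on $\pi(\cW\setminus\cG)$ when the constant $\eta_1$ is small. We may assume that $\psi\ge0$ and that $\mu=\psi^2\pi$ is a probability.

Put $h_0=H/20+2u_0$ and $h_k=h_{k-1}+3\zeta+2u_k$. Then $h_{k_*}+3\zeta\le H/4$. Call a $k$-block \emph{good} if at least half of its lines have $M_j\le h_k$. On $\cG$, a $k$-block that is not good has $r_k/4$ lines on each of which $w\ge h_k-u_k$ at $\rho_k$ consecutive indices. Let $E_k$ be the event that $k$ is the first index for which some $k$-block is not good.

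Let $k\ge1$. Suppose that $E_k$ occurs and that the $k$-block $J$ is not good. Let $J^-$ and $J^+$ be the two $(k-1)$-blocks adjacent to the one containing $J$. They are good, so at least a quarter of the pairs $(a,b)\in J^-\times J^+$ have $m_{ab}\le h_{k-1}+3\zeta$. For these pairs the function $F$ of \eqref{fine}, with $m=m_{ab}$ and $\rho=\rho_k$, is at least $V_k$.

Lemma \ref{two} applies, by Lemma \ref{max} and because $r\le6r_k$ and $V_k^2/(r^3\rho_k)\ge cH^2/(k+1)^8\ge\zeta^2$. Average \eqref{fine} over the pairs and sum over $J$. Each line lies between $J^-$ and $J^+$, or in them, for a bounded number of $J$. Hence, up to a negligible term,
\[
\mu(E_k)\le Cr_k^5\ell V_k^{-2}\cD(\psi)\le C2^{-k}(k+1)^{12}\ell^2H^{-2}\cD(\psi).
\]
The same bound holds for $k=0$. There we take $(a,b)=(-2\ell,2\ell)$ and $m=H/20$, and we use Lemma \ref{far}.

Suppose finally that $A$ occurs and no $E_k$ does. Some $k_*$-block $J$ has a line with $M_j>H/4$, and its two neighbors are good $k_*$-blocks. For a quarter of the pairs $(a,b)$ taken from these neighbors, $\max_JM_j>m_{ab}$. By \eqref{crude}, this case has probability at most $Cr_{k_*}^2H^6\cD(\psi)\le C\ell^2H^{-2}\cD(\psi)$, up to a negligible term. Summing over all cases ends the proof.
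\end{proof}

\section{A local lower bound}\label{loc}

We return to plane partitions. Let $U=\N^3\setminus\Pi$. For $y\in U$ and $\nu\in\cS$, define the \emph{excess}
\[
e_y(\nu)=\nu\cdot y-\min_{x\in U}\nu\cdot x .
\]
It is nonnegative and convex in $\nu$. We call $y$ a \emph{$(\delta,h)$-ridge point} if the convex set $\{\nu\in\cS:e_y(\nu)\le h\}$ has diameter at least $\delta$.

Fix a large constant $R$, and put $K=20R^2$ and $B=K^{2200}$. A \emph{class} is a pair of integers $(k,m)$ with $k\ge k_0$ and $k\le m\le21k$, where $k_0$ is a large constant. Its parameters are
\[
\delta=\delta_k=B^{-k},\qquad h=K^m,\qquad\lambda=h/\delta .
\]
Given a class, let $\|u\|_\nu=\max(|u|/\lambda,|\nu\cdot u|/h)$. Choose a maximal $\delta R^{-2}$-separated set $\mathcal N\subset\cS$. For each $\nu\in\mathcal N$, choose a maximal subset $\mathcal Z_\nu\subset\Z^3$ that is $1$-separated for $\|\cdot\|_\nu$. A \emph{test} of the class is a triple $\tau=(\nu,\nu',z)$ with $\nu,\nu'\in\mathcal N$ and $z\in\mathcal Z_\nu$.

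We say that $\Pi$ \emph{triggers} $\tau$ at $y\in U$ if $\|y-z\|_\nu\le1$ and there are $\tilde\nu,\tilde\nu'\in\cS$, within $\delta R^{-2}$ of $\nu,\nu'$, with
\[
|\tilde\nu-\tilde\nu'|=\delta,\qquad e_y(\tilde\nu)\le h,\qquad e_y(\tilde\nu')\le h .
\]
Some test is triggered at every $(\delta,h)$-ridge point. Put
\[
\Sigma_\tau=\{x:\ \|x-z\|_\nu\le R^2,\ \ \nu\cdot(x-z)\ge-6h,\ \ \nu'\cdot(x-z)\ge-6h\}.
\]
A \emph{fiber} of $\tau$ is a connected component of the set of plane partitions under flips at sites of $\Sigma_\tau$. Fibers are finite. Let $\cE_{\tau,\cC}$ be the part of $\cE$ due to these flips in the fiber $\cC$.

\begin{prop}\label{local}
If $R$ and then $k_0$ are large, there is $c>0$ such that for every class, test, fiber and function $\psi$,
\[
\cE_{\tau,\cC}(\psi)\ge c\,\delta^2\sum_{\Pi\in\cC}\psi(\Pi)^2\big(\1\{\Pi\text{ triggers }\tau\}-\lambda^{-300}\big).
\]
\end{prop}

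\begin{proof}
We may assume that some member of $\cC$ triggers $\tau$. For that member, every $x\in U$ has $\tilde\nu\cdot(x-y)\ge-h$ and $\tilde\nu'\cdot(x-y)\ge-h$. By the triangle inequality,
\begin{equation}\label{wedge}
U\cap\{x:\|x-z\|_\nu\le R^2\}\subset\Sigma_\tau .
\end{equation}
Since only sites of $\Sigma_\tau$ are flipped, \eqref{wedge} holds throughout $\cC$.

Let $\Gamma$ be the line through $z$ orthogonal to $\nu$ and $\nu'$. Its direction $u$ is nearly orthogonal to $(1,1,1)$. Permute the axes so that $|u_3|$ is the smallest coordinate. Then $|u_3|\le|u_1-u_2|/2$. Place the origin of the positions $(i,j)$ at $z$, so that $|i|\le|j|/2$ along $\Gamma$. Let $P_0$ be the plane through $z$ with normal $(\nu+\nu')/2$. Put
\[
\ell=\lceil R\lambda\rceil,\qquad H=\sqrt R\,h,\qquad Q=[-\ell,\ell]^2 .
\]
Condition \eqref{range} holds by the choice of $B$. The sites over $Q$ whose height is within $2H$ of $P_0$ satisfy $\|x-z\|_\nu\le R^2$. So \eqref{wedge} shows that every surface of $\cC$ satisfies
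\[
X(v)\ge P_0(v)+\min\{2H,\ c\,\delta\,{\rm dist}(v,\Gamma)\}-Ch,\qquad v\in Q .
\]
Here the distance is to the projection of $\Gamma$, and $c,C$ do not depend on $R$.

Round the slope of $P_0+H/2$ to obtain a plane $P$ with $W$ an integer. This changes it by at most one on $Q$. For $R$ large we have $X\ge P-H$ on $Q$. We also have $X\ge P+H$ on the boundary of $Q$, except on two intervals $I_\pm\times\{\pm\ell\}$ of length $C\sqrt R\lambda\le\eta\ell$. A surface that triggers $\tau$ is below $P_0+Ch<P-H/4$ at a position with $|i|,|j|\le\ell/4$.

Let $X_t$ be the dynamics in $\cC$, from any initial state. Let $Y_t$ be the wall process for these $P,\ell,H,I_\pm$, started from $\pi(\cdot|\cT\cap\cG)$ and using the same clocks in the interior of $Q$. Then $Y_t\le X_t$ on $Q$ for all $t$. Indeed, this holds at time zero, and the wall ensures it on the boundary of $Q$. Suppose that the two surfaces agree at an interior position. A downward flip of $X$ there is also allowed for $Y$. An upward flip of $Y$ adds a site which lies in $\Sigma_\tau$ by \eqref{wedge}, so it is also allowed for $X$. In particular, $Y_t\in A$ whenever $X_t$ triggers $\tau$.

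Let $\Lambda=H^2/(C\ell^2)$, with $C$ from Proposition \ref{static}, and let $\eps=\lambda^{-300}/2$. That proposition shows that the Feynman--Kac semigroup of $Y$, with potential $\Lambda(\1_A-2\eps)$ and killed on leaving $\cG$, has norm at most $e^{-\Lambda\eps t}$ in $L^2(\pi)$. The density $f$ of $Y_0$ has $\|f\|^2\le2e^{C_0H^2}$, by Lemma \ref{low}(a). By reversibility, the rate $q$ of exit from $\cG$ has $\|q\|^2\le\ell^Ce^{-(C_0+1)H^2}$. Let
\[
\Phi(t)=\sup_{s\le t}\ \max_{X_0\in\cC}\ \E\exp\int_0^s\Lambda\big(\1\{X_r\text{ triggers }\tau\}-2\eps\big)\,dr .
\]
The Markov property at the exit time of $Y$ from $\cG$ gives
\[
\Phi(t)\le\|f\|+\frac{\|f\|\,\|q\|}{\Lambda\eps}\,\Phi(t)\le\|f\|+\frac12\Phi(t).
\]
So $\Phi$ is bounded. Hence the generator of $X$ plus the potential $\Lambda(\1\{\text{triggers }\tau\}-2\eps)$ has no positive eigenvalue. As $\Lambda\ge c\,\delta^2$, this is the claim.
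\end{proof}

\section{The bound for plane partitions}\label{sum}

We now add the local bounds. The difficulty is that one flip may be used by tests of many classes. From here on constants may depend on $R$ and $k_0$.

Call a $(\delta,h)$-ridge point \emph{isolated} if there is no $(B\delta,Kh)$-ridge point within distance $K\lambda$ of it. Give the pair $(\tau,\cC)$, of class $(k,m)$, the weight $\delta^5$ if some member of $\cC$ triggers $\tau$. Give it the additional weight $2^{k-m}$ if some member triggers $\tau$ at an isolated point. All other pairs have weight zero.

We shall use the following remark. Let $\Pi,\Pi^*$ lie in one fiber and let $t=\lceil3R^2h\rceil$. The translation by $(t,t,t)$ takes $\Sigma_\tau$ off itself, and so it maps $U$ into $U^*$ and $U^*$ into $U$. Therefore
\begin{equation}\label{shift}
\Big|\min_{x\in U}\nu\cdot x-\min_{x\in U^*}\nu\cdot x\Big|\le t\qquad\text{for all }\nu\in\cS .
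\end{equation}

\begin{lm}\label{overlap}
For each flip, the total weight of the pairs $(\tau,\cC)$ for which it appears in $\cE_{\tau,\cC}$ is at most $C$.
\end{lm}

\begin{proof}
Let the flip add the site $x$ to $\Pi$, and write $\cS_h=\{\nu\in\cS:e_x(\nu)\le Kh/2\}$. Suppose that it appears in $\cE_{\tau,\cC}$ and that $\Pi^*\in\cC$ triggers $\tau$ at $y$. Then $\|x-z\|_\nu\le R^2$, which leaves a bounded number of $z$ for each $\nu$. So at most $C\delta^{-4}$ tests of each class are involved, and the weights $\delta^5$ have a bounded sum.

By \eqref{shift}, the normals $\tilde\nu,\tilde\nu'$ have excess at most $4(R^2+1)h+h+t\le Kh/2$ at $x$. So they belong to $\cS_h$. Suppose now that $y$ is isolated. Then $\cS_h$ has diameter less than $B\delta$, since otherwise $x+(t,t,t)$ would be a $(B\delta,Kh)$-ridge point of $\Pi^*$ within distance $K\lambda$ of $y$. Thus
\begin{equation}\label{diam}
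\delta_k\le{\rm diam}\,\cS_{K^m}<\delta_{k-1},
\end{equation}
and only a bounded number of $\nu,\nu'$ are possible in this class. For fixed $m-k$, the diameter in \eqref{diam} is nondecreasing in $k$ while $\delta_k$ decreases, so \eqref{diam} holds for at most one $k$. Summing $C2^{k-m}$ over the values of $m-k$ ends the proof.
\end{proof}

Let $N_{k,m}$ count the tests of class $(k,m)$ triggered by $\Pi$, and $N^*_{k,m}$ those triggered at an isolated point. Let $N'_{k,m}$ count those triggered by some member of the fiber of $\Pi$. Put
\[
V(\Pi)=\sum_{k,m}\delta^2\big(\delta^5N_{k,m}+2^{k-m}N^*_{k,m}\big),\qquad
V'(\Pi)=2\sum_{k,m}\lambda^{-300}N'_{k,m}.
\]

\begin{lm}\label{abp}
There is $c>0$ such that $V(\Pi)\ge c$ for every plane partition.
\end{lm}

\begin{proof}
Write $\lambda_k=K^k/\delta_k$. For $\nu\in\cS$ choose $y(\nu)\in U$ with zero excess. Let $k(\nu)$ be the least $k\ge k_0$ for which $y(\nu)$ is a $(\delta_k,K^k)$-ridge point. It is finite because $e_y$ is continuous. If a test with $k=k_0$ is triggered, then $V\ge\delta_{k_0}^7$. So assume that none is. Then $k(\nu)>k_0$ for all $\nu$.

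Tile space by cubes of diameter $\lambda_{k-1}$, and let $n_k$ be the number of them that contain a $(\delta_k,K^k)$-ridge point. Suppose that $k(\nu)=k(\nu')=k$ and that $y=y(\nu)$ and $y'=y(\nu')$ are in the same cube. Then
\[
e_y(\nu')=\nu'\cdot(y-y')\le(\nu'-\nu)\cdot(y-y')\le|\nu-\nu'|\lambda_{k-1}.
\]
If $|\nu-\nu'|\ge\delta_{k-1}$, convexity would make $y$ a $(\delta_{k-1},K^{k-1})$-ridge point, contrary to the definition of $k(\nu)$. So $\cS$ is covered by $n_k$ sets of diameter at most $\delta_{k-1}$, for $k>k_0$. Comparing areas,
\begin{equation}\label{area}
\sum_{k>k_0}\delta_k^2n_k\ge c .
\end{equation}

Start from a ridge point in one of these cubes, in the class $(k,k)$. If the current point, of class $(k',m')$, is not isolated, move to a ridge point of class $(k'-1,m'+1)$ within distance $K\lambda$. Stop when the point is isolated or $k'\le k/10$. The pairs visited satisfy $m'=2k-k'\le21k'$, and $k'=k_0$ is never reached, so they are classes. Each step multiplies $\lambda$ by $K/B$. Hence the total displacement is at most $2K\lambda_k$.

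A test is triggered at the final point. If that point is isolated, the test contributes at least $\delta_{k'}^24^{k'-k}\ge\delta_k^2$ to $V$. If $k'\le k/10$, it contributes at least $\delta_{k'}^7\ge\delta_k^2$. The test determines $k=(k'+m')/2$, and it determines the initial cube up to a bounded number of choices. So \eqref{area} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pp}]
We first bound $V'$. Suppose that a test of class $(k,m)$ is triggered by a member of the fiber of $\Pi$. By \eqref{shift}, $\Pi$ has a $(\delta,Kh)$-ridge point within distance $K\lambda$ of $z$. This is also a ridge point for the class $(22k,22k)$. So $\Pi$ triggers a test of that class whose center is within $2\lambda_{22k}$ of $z$. A ball of this radius contains the centers of at most $C\delta_k^{-4}\lambda_{22k}^3\le B^{80k}$ tests of class $(k,m)$. Hence
\[
N'_{k,m}\le B^{80k}N_{22k,22k},\qquad
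V'\le\sum_{k\ge k_0}42k\,B^{-220k}N_{22k,22k}.
\]
The series is finite, because counting the sites of small excess gives $N_{k,k}\le C(\Pi)\,\delta_k^{-4}K^{3k}$. In $V$ the coefficient of $N_{22k,22k}$ is $B^{-154k}$. Thus $V'\le V/2$.

Multiply the inequalities of Proposition \ref{local} by the weights and add them. By Lemmas \ref{overlap} and \ref{abp},
\[
C\,\cE(\psi)\ge\sum_\Pi\psi(\Pi)^2\big(V(\Pi)-V'(\Pi)\big)\ge\frac c2\sum_\Pi\psi(\Pi)^2 .\qedhere
\]
\end{proof}

\section*{References}
{\small\parindent0pt\parskip2pt

Aggarwal, A., Toninelli, F. (2026). Mixing times for Glauber dynamics of lozenge tilings of the hexagon. arXiv:2605.26664.

Bodineau, T., Martinelli, F. (2002). Some new results on the kinetic Ising model in a pure phase. \emph{J. Stat. Phys.} 109.

Caffarelli, L., Silvestre, L. (2009). Regularity theory for fully nonlinear integro-differential equations. \emph{Comm. Pure Appl. Math.} 62.

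Caputo, P., Martinelli, F., Simenhaus, F., Toninelli, F.L. (2011). ``Zero'' temperature stochastic 3D Ising model and dimer covering fluctuations: a first step towards interface mean curvature motion. \emph{Comm. Pure Appl. Math.} 64.

Caputo, P., Martinelli, F., Toninelli, F.L. (2012). Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach. \emph{Comm. Math. Phys.} 311.

Davies, E.B. (1989). \emph{Heat Kernels and Spectral Theory.} Cambridge University Press.

Dunlop, F., Ferrari, P.A., Fontes, L.R.G. (2002). A dynamic one-dimensional interface interacting with a wall. \emph{J. Stat. Phys.} 107.

Ferrari, P.A., Fontes, L.R.G., Niederhauser, B.M., Vachkovskaia, M. (2004). The serial harness interacting with a wall. \emph{Stochastic Process. Appl.} 114.

Fisher, D.S., Huse, D.A. (1987). Dynamics of droplet fluctuations in pure and random Ising systems. \emph{Phys. Rev. B} 35.

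Fontes, L.R., Schonmann, R.H., Sidoravicius, V. (2002). Stretched exponential fixation in stochastic Ising models at zero temperature. \emph{Comm. Math. Phys.} 228.

Ganguly, S., Gheissari, R. (2026). Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180.

Hough, J.B., Krishnapur, M., Peres, Y., Vir\'ag, B. (2006). Determinantal processes and independence. \emph{Probab. Surv.} 3.

Lacoin, H. (2013). Approximate Lifshitz law for the zero-temperature stochastic Ising model in any dimension. \emph{Comm. Math. Phys.} 318.

Lifshitz, I.M. (1962). Kinetics of ordering during second-order phase transitions. \emph{Soviet Phys. JETP} 15.

Luby, M., Randall, D., Sinclair, A. (2001). Markov chain algorithms for planar lattice structures. \emph{SIAM J. Comput.} 31.

Wilson, D.B. (2004). Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14.
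}
\end{document}
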